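# Semi-ampleness of relative canonical bundles in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract**

The relative log canonical bundle of a family of log canonically polarized $F$-pure pairs, of index prime to the characteristic, is shown to be semi-ample. The fibres may have any dimension and the base need not be proper. This was known for stable curves, and it is false in characteristic zero. The proof rests on a criterion which produces sections from multilinear maps into a Frobenius pullback. Further applications concern pluricanonical direct images, and the base locus when the fibres are only log canonical.

### Introduction and statement of results

For a flat family $f:X\to T$ of canonically polarized varieties, $\omega_{X/T}$ is ample along the fibres. Its behavior in the other directions is the subject of the semi-positivity theorems, which say that $\omega_{X/T}$ is nef when the fibres have mild singularities. Nefness by itself produces no sections. One would like to know whether $\omega_{X/T}$ is *semi-ample*, that is, whether some power of it is generated by global sections.

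For stable curves the answer depends on the characteristic. Keel proved that it is yes in characteristic $p$ and no in characteristic zero [Kee99, 0.4]. For fibres of higher dimension in characteristic $p$, Patakfalvi proved nefness when the fibres are $F$-pure [Pat14]. To our knowledge, semi-ampleness has been open even for surfaces with normal crossings. We prove it here in all dimensions.

0.1 *Definition.* Let $T$ be a Noetherian scheme or algebraic stack over $\mathbb F_p$, and let $r$ be a positive integer prime to $p$. A *family of pairs* $f:(X,\Delta)\to T$ consists of:

1. a flat projective map $f$ whose geometric fibres are reduced, $S_2$, and of pure dimension $n$;
2. an open set $U\subset X$ on which $f$ is Gorenstein, with complement of codimension at least two in each fibre;
3. a relative effective Cartier divisor $D$ on $U$ such that $\omega_{U/T}^{\otimes r}(D)$ extends to a line bundle on $X$.

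We put $\Delta=D/r$ and write $r(K_{X/T}+\Delta)$ for this line bundle. A *pair* is a family over an algebraically closed field. A pair $(G,\Delta)$ is *$F$-pure* if the Frobenius trace
$$F^e_*\mathcal O_G\big((1-q)(K_G+\Delta)\big)\to\mathcal O_G$$
is surjective for one, equivalently every, $q=p^e>1$ with $q\equiv1 \pmod r$.

The trace is recalled in (2.1). This condition, also called sharp $F$-purity, is the Frobenius counterpart of semi-log canonicity.

0.2 THEOREM. *Let $f:(X,\Delta)\to T$ be a family of pairs with $F$-pure geometric fibres, and let $M$ be a semi-ample line bundle on $X$. If*
$$H=K_{X/T}+\Delta+M$$
*is $f$-ample, then $H$ is semi-ample.*

The main case is $M=0$. We do not assume that $H$ is big, that $T$ is proper or normal, or that the ground field is finite.

0.3 COROLLARY. *In characteristic $p$ the following are semi-ample:*

1. *$\omega_{X/T}$, for any flat family of projective normal crossing varieties with ample dualizing sheaf;*
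2. *$\omega_\pi(\sum x_i)\otimes \mathrm{ev}^*\mathcal O(3)$, on the universal curve over the stack of pointed stable maps to $\mathbb P^N$ of any given genus and degree;*
3. *$K_X+\Delta$, for a family as in (0.2) with $M=0$ over a smooth projective variety $T$ with $K_T$ semi-ample.*

*Direct images.* The sections in (0.2) come from a stronger statement about vector bundles. A vector bundle $E$ is called semi-ample if $\mathcal O_{\mathbb P(E)}(1)$ is.

0.4 THEOREM (assumptions as in (0.2)). *Suppose $T$ is a scheme of finite type over an algebraically closed field. For all sufficiently divisible $m$:*

1. *Given a closed point $t$, there are a finite flat map $Z\to T$ and a point $z$ over $t$ such that every section of $mH$ on $X_z=X_t$ extends to $X\times_TZ$.*
2. *The vector bundle $f_*\mathcal O_X(mH)$ is semi-ample.*
3. *Its pullback to some finite surjective cover of $T$ is globally generated.*

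*Log canonical fibres.* A log canonical pair need not be $F$-pure; the cone over a supersingular elliptic curve is an example. We do not know whether (0.2) holds for all semi-log canonical fibres, or when $p$ divides the index. For log canonical fibres we can locate the possible base points.

0.5 *Definition.* Let $(G,\Delta)$ be a pair and $\Sigma\subset G$ a closed set of codimension at least two. An *$F$-pure modification along $\Sigma$* is a map $\pi:Y\to G$ from an $F$-pure pair $(Y,\Gamma)$, with the same $r$, such that:

1. $Y\setminus\pi^{-1}(\Sigma)$ is dense in $Y$, and $\pi$ identifies it with $G\setminus\Sigma$, compatibly with the boundaries;
2. $-E$ is $\pi$-ample for some effective Cartier divisor $E$ supported in $\pi^{-1}(\Sigma)$;
3. the identification in (1) extends to a map $\pi^*\mathcal O(r(K_G+\Delta))\to\mathcal O(r(K_Y+\Gamma))$.

For instance, a log resolution of a log canonical pair satisfying (1) and (2) is such a modification. One takes for $\Gamma$ the strict transform of $\Delta$ plus the reduced exceptional divisor.

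0.6 THEOREM. *Let $f:(X,\Delta)\to T$ be any family of pairs, let $M$ be a semi-ample line bundle, and suppose $H=K_{X/T}+\Delta+M$ is $f$-ample. If a geometric fibre $G$ has an $F$-pure modification along $\Sigma$, then the stable base locus of $H$ meets $G$ only in $\Sigma$.*

No condition beyond (0.1) is placed on the other fibres. Theorem (0.2) is the case $\Sigma=\emptyset$.

0.7 COROLLARY (notation as in (0.6)). *Let $T$ be a projective curve over an algebraically closed field, and let $n=2$. Suppose the closed fibres are $F$-pure away from finitely many points of $X$, and are normal and log canonical at those points. Then $H$ is semi-ample.*

*The criterion.* All of this follows from a statement in which no canonical bundle appears. For a vector bundle $V$ and $q=p^e$, write $V^{(q)}$ for its pullback by the $e$-th Frobenius.

0.8 *Definition.* A *Frobenius system* on $V$ is a finite collection of $\mathcal O_T$-linear maps
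$$\Phi_\lambda:V^{\otimes a}\to V^{(q)},\qquad 1\le a<q.$$
If $t$ is a geometric point of $T$, a subspace $W\subset V_t$ is *reproduced* by the system if
$$W^{(q)}\subset\sum_\lambda\Phi_\lambda(W^{\otimes a}).$$

0.9 THEOREM. *Let $V$ be a vector bundle of rank $\rho$ on $T$ with a Frobenius system. Let $g:X\to T$ be a map, and let $\epsilon:g^*V\to L$ be a map to a line bundle. Let $x$ be a geometric point of $X$. If some reproduced subspace of $V_{g(x)}$ has nonzero image in $L_x$, then for some $1\le j\le q^{\rho^2}$ there is a global section of $L^{\otimes j}$ which does not vanish at $x$.*

In the application with $M=0$, the bundle $V$ is $f_*\mathcal O_X(mH)$, and $\Phi$ is multiplication followed by the Frobenius trace. Then $a=q-(q-1)/m$, which is less than $q$.

*Earlier work.* Semi-positivity for families of curves in characteristic $p$ goes back to Szpiro and Kollár [Szp81], [Kol90]. Keel obtained semi-ampleness from his criterion for nef and big line bundles, by an induction over the boundary strata of $\overline M_{g,n}$. Our proof uses no description of the boundary, and it recovers his result for stable pointed curves.

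In higher dimension the closest results are those of Patakfalvi [Pat14], Patakfalvi, Schwede and Zhang [PSZ18], and Ejiri [Eji17], on nefness and weak positivity. For nefness in characteristic zero, see [Fjn18]. There semi-ampleness fails for the direct images in Fujita's question [CD17], and for the moduli part in Shokurov's conjecture [ACSS21].

We take the relative trace from [PSZ18]. The way its surjectivity on sections is deduced from a vanishing theorem, in (2.3), is standard; compare [Sch14] and [Pat14]. Finite covers defined by equations with leading term $x^q$ are also classical. They occur for $a=1$ in the work of Lange and Stuhler [LS77], and in the equational lemma of Hochster and Huneke [HH92]. Here such equations are formed from the trace and the multiplication of sections together.

*Contents.* Section 1 proves (0.9). Section 2 collects what we need about the trace. Section 3 gives examples showing the limits of (0.2). Theorems (0.2) and (0.6) and their corollaries are proved in Section 4, and (0.4) in Section 5.

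0.10 *Notation and conventions.* Schemes and stacks are Noetherian, and of characteristic $p$ except in Section 3. Tensor products of line bundles are often written additively, and pullbacks are often omitted from the notation. We use $\mathbb P(E)$ for the space of rank one quotients.

The *stable base locus* of $H$ is the intersection of the base loci of its positive Cartier multiples. By the Noetherian hypothesis it is empty exactly when $H$ is semi-ample.

A section $v$ of $V$ pulls back to a section $v^{(q)}$ of $V^{(q)}$. In a local basis,
$$\Big(\sum x_ie_i\Big)^{(q)}=\sum x_i^q\,e_i^{(q)}.$$
This operation commutes with base change. Over an algebraically closed field it is bijective.

## 1. Proof of the criterion

We need two elementary facts about finite flat maps.

1.1 LEMMA. *Let $R$ be a ring, and let $P_1,\dots,P_N\in R[x_1,\dots,x_N]$ have total degree less than $q$. Then*
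$$R[x_1,\dots,x_N]/(x_1^q-P_1,\dots,x_N^q-P_N)$$
*is a free $R$-module of rank $q^N$.*

*Proof.* Call a monomial *reduced* if all its exponents are less than $q$. Replacing $x_i^q$ by $P_i$ lowers the degree, so the reduced monomials span the quotient.

Suppose a nonzero combination $h$ of reduced monomials equals $\sum g_i(x_i^q-P_i)$. Choose the $g_i$ with $d=\max\deg g_i$ minimal, and let $\bar g_i$ be their parts of degree $d$. Then $\sum\bar g_ix_i^q$ is the part of $h$ of degree $d+q$. It involves no reduced monomial, so it is zero.

Since $x_1^q,\dots,x_N^q$ is a regular sequence, $\bar g_i=\sum_jb_{ij}x_j^q$ for an alternating matrix $(b_{ij})$ of forms of degree $d-q$. Replacing $g_i$ by $g_i-\sum_jb_{ij}(x_j^q-P_j)$ leaves $h$ unchanged and lowers $d$. This is a contradiction. □

1.2 LEMMA. *Let $\nu:X'\to X$ be finite and flat of degree $N$, let $L$ be a line bundle on $X$, and let $s\in H^0(X',\nu^*L)$. If $s$ is nonzero at some point over $x\in X$, then for some $1\le j\le N$ there is a section of $L^{\otimes j}$ which is nonzero at $x$.*

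*Proof.* Multiplication by $s$ is a map $\nu_*\mathcal O_{X'}\to\nu_*\mathcal O_{X'}\otimes L$. The coefficients of its characteristic polynomial are sections $e_j\in H^0(X,L^{\otimes j})$, for $1\le j\le N$. If they all vanish at $x$, then $s$ is nilpotent on the fibre over $x$, by the Cayley–Hamilton theorem. This contradicts the hypothesis. □

1.3 *Construction.* Let $V$ and $\Phi_\lambda$ be as in (0.9), and let $\mathbb V\to T$ be the total space of $V^{\oplus\rho}$. Its points are tuples $(v_1,\dots,v_\rho)$. Let $\mathbb A$ be the affine space over $\mathbb F_p$ with coordinates $c_{i\lambda I}$, where $1\le i\le\rho$ and $I=(I_1,\dots,I_a)\in\{1,\dots,\rho\}^a$. Define $\mathcal Z\subset\mathbb V\times\mathbb A$ by the equations

$$v_i^{(q)}=\sum_{\lambda,I}c_{i\lambda I}\,\Phi_\lambda(v_{I_1}\otimes\dots\otimes v_{I_a}),\qquad 1\le i\le\rho. \tag{1.3.1}$$

Both sides are sections of the pullback of $V^{(q)}$, so $\mathcal Z$ is globally defined.

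1.4 PROPOSITION.

1. *The map $\mathcal Z\to T\times\mathbb A$ is finite and flat of degree $q^{\rho^2}$.*
2. *Let $t\in T(k)$ be a geometric point, and let $w_1,\dots,w_\rho$ span a reproduced subspace $W\subset V_t$. Then $(w_1,\dots,w_\rho,c)\in\mathcal Z(k)$ for some $c\in\mathbb A(k)$.*

*Proof.* In a local basis of $V$, write $v_i=\sum_lx_{il}e_l$. Then (1.3.1) consists of $\rho^2$ equations $x_{il}^q=P_{il}$, with $P_{il}$ homogeneous of degree $a<q$ in the $x$'s. Thus (1) follows from (1.1).

The tensors $w_{I_1}\otimes\dots\otimes w_{I_a}$ span $W^{\otimes a}$. Since $W$ is reproduced, each $w_i^{(q)}$ is a linear combination of their images under the $\Phi_\lambda$. The coefficients give $c$. □

*Proof of* (0.9). Choose $w_1,\dots,w_\rho$ spanning the given subspace, with $w_1$ having nonzero image in $L_x$. Take $c$ as in (1.4.2).

On $X\times_T\mathcal Z$ we have the section $\epsilon(v_1)$ of the pullback of $L$. It is nonzero at a point over $(x,c)\in X\times\mathbb A$. By (1.4.1) and (1.2), for some $j\le q^{\rho^2}$ there is an element of
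$$H^0(X\times\mathbb A,L^{\otimes j})=H^0(X,L^{\otimes j})\otimes_{\mathbb F_p}\mathbb F_p[c_{i\lambda I}]$$
which is nonzero at $(x,c)$. View it as a polynomial in the $c_{i\lambda I}$. One of its coefficients is nonzero at $x$. □

1.5 *Remark.* The inequality $a<q$ cannot be weakened. Every line bundle $V$ has an isomorphism $V^{\otimes q}\cong V^{(q)}$.

## 2. The Frobenius trace in families

2.1 *The trace.* Let $f:(X,\Delta)\to T$ be a family of pairs over a scheme, and let $q=p^e\equiv1\pmod r$. Let $X^{(q)}$ be the base change of $X$ by the $e$-th Frobenius of $T$, and let $F:X\to X^{(q)}$ be the relative Frobenius, a finite $T$-morphism. A line bundle $N$ on $X$ pulls back to a line bundle $N'$ on $X^{(q)}$, and $F^*N'=N^{\otimes q}$.

On $U$, duality gives a trace map
$$F_*\omega_{U/T}\to\omega_{U^{(q)}/T}=(\omega_{U/T})'.$$
It is compatible with arbitrary base change and with composition of Frobenius maps; see [Con00, §3.6] and [PSZ18, §2]. Tensoring with the inverse of the target gives $F_*\omega_{U/T}^{\otimes(1-q)}\to\mathcal O_{U^{(q)}}$. Restrict this to the sections vanishing on $(q-1)\Delta$. We obtain, over $U^{(q)}$, a map

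$$\phi:F_*\mathcal O_X\big((1-q)(K_{X/T}+\Delta)\big)\to\mathcal O_{X^{(q)}}. \tag{2.1.1}$$

By flatness and the $S_2$ condition on the fibres, $\mathcal O_{X^{(q)}}$ has depth at least two at every point outside $U^{(q)}$. Hence $\phi$ extends uniquely to $X^{(q)}$. By uniqueness, the extension also commutes with base change.

Over an algebraically closed field, $X^{(q)}\to X$ is an isomorphism of schemes, and $\phi$ is the map in (0.1). Let $q_0>1$ be the least power of $p$ congruent to $1$ modulo $r$. Every admissible $q$ is a power of $q_0$, and the trace for $q$ is a composite of twists of the trace for $q_0$. This is why surjectivity does not depend on $q$.

2.2 *The trace on sections.* Let $N$ be a line bundle with $R^if_*N=0$ for $i>0$. Then $f_*N$ is a vector bundle whose formation commutes with base change. Tensoring (2.1.1) with $N'$ and pushing forward gives an $\mathcal O_T$-linear map

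$$\tau:f_*\mathcal O_X\big(qN-(q-1)(K_{X/T}+\Delta)\big)\to(f_*N)^{(q)}. \tag{2.2.1}$$

This is compatible with base change, so it is also defined when $T$ is a stack.

For a pair over an algebraically closed field, $\tau$ is defined for every $N$. There we use $v\mapsto v^{(q)}$ to identify the target with $H^0(N)$, which makes $\tau$ the usual $q^{-1}$-linear trace.

2.3 LEMMA. *Let $(Y,\Gamma)$ be an $F$-pure pair and $A$ an ample, globally generated line bundle on $Y$. Let $M$ be a line bundle such that $bM$ is generated by sections $u_1,\dots,u_s$, for some $b\geq1$. For all sufficiently large $d$ and all $c\ge0$, the following hold with $N=dA+cM$.*

1. *For every $q\equiv1\pmod r$, the map*
$$\tau:H^0\big(qN-(q-1)(K_Y+\Gamma)\big)\to H^0(N)$$
*is surjective.*
2. *For all $l\ge1$ and $j\ge0$, the space $H^0(ldA+(c+jb)M)$ is spanned by products $u\,w_1\cdots w_l$, where $u$ is a monomial of degree $j$ in the $u_i$, $w_1\in H^0(N)$, and $w_2,\dots,w_l\in H^0(dA)$.*

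*Proof.* Write $q_0=p^{e_0}$. Define $\mathcal B$, $\mathcal R$, $\mathcal R'$ by the exact sequences
$$0\to\mathcal B\to F^{e_0}_*\mathcal O_Y\big((1-q_0)(K_Y+\Gamma)\big)\to\mathcal O_Y\to0,$$
$$0\to\mathcal R\to H^0(A)\otimes\mathcal O_Y\to A\to0,$$
$$0\to\mathcal R'\to\mathcal O_Y^{\oplus s}\to M^{\otimes b}\to0.$$

Fujita's vanishing theorem [Fuj83a] says that for a coherent sheaf $\mathcal G$ and $d\gg0$,

$$H^1\big(Y,\mathcal G\otimes\mathcal O(dA+P)\big)=0\quad\text{for every nef line bundle }P. \tag{2.3.1}$$

Take $d$ so large that this holds for $\mathcal B$, $\mathcal R$ and $\mathcal R'$, and that $dA-(K_Y+\Gamma)$ is nef. Note that $M$ is nef.

For (1), put
$$N_i=q_0^iN-(q_0^i-1)(K_Y+\Gamma)=N+(q_0^i-1)(N-K_Y-\Gamma).$$
This is $dA$ plus a nef line bundle. Tensoring the first sequence with $N_i$ and using (2.3.1), we see that $H^0(N_{i+1})\to H^0(N_i)$ is surjective. The map in (1) is a composite of these maps.

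For (2), the other two sequences show that the multiplication maps
$$H^0(A)\otimes H^0(dA+P)\to H^0(dA+P+A),$$
$$H^0(dA+P)^{\oplus s}\to H^0(dA+P+bM)$$
are surjective for every nef $P$. Starting from $H^0(N)$, apply the first $(l-1)d$ times and the second $j$ times. Then group the sections of $A$ into products of $d$ factors. □

2.4 LEMMA. *Suppose the data of (2.3) are given on a family of pairs over a scheme $T$, with $F$-pure geometric fibres. Assume $A$ is $f$-ample and $f$-generated, and $R^if_*A=0$ for $i>0$. Then one lower bound for $d$ serves for all geometric fibres.*

*Proof.* The three sequences are defined on the family, the first of them on $X^{(q_0)}$. Each kernel is the kernel of a surjection of $T$-flat sheaves. So it is flat, and it restricts to the corresponding kernel on each fibre.

The nef line bundles used in the proof of (2.3) are restrictions of relatively nef line bundles on the family. The relative form of Fujita's theorem [Klr03, 1.5] gives the vanishing of all higher direct images of $\mathcal G\otimes\mathcal O(dA+P)$, for $d\gg0$ and all relatively nef $P$. By flatness, (2.3.1) then holds on every fibre for these $P$. Finally, $dA-(K_{X/T}+\Delta)$ is $f$-ample for $d\gg0$. □

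## 3. Counterexamples

In this section $C$ is a smooth projective curve of genus $g\ge2$ over an algebraically closed field $k$. Let $\pi_1,\pi_2$ be the projections of $S=C\times C$, let $\delta$ be the diagonal, and put $L=\omega_{\pi_1}(\delta)$. The next computation is Keel's [Kee99, 3.3–3.4], read in arbitrary characteristic.

3.1 LEMMA. *If $mL$ is globally generated, then $m(2g-2)=0$ in $k$.*

*Proof.* By adjunction $L|_\delta$ is trivial. So $mL$ has a section with no zero on $\delta$, and it is trivial on the first order neighborhood $2\delta$. The same holds with the two factors exchanged.

Hence $\pi_1^*\omega_C^{\otimes m}\cong\pi_2^*\omega_C^{\otimes m}$ on $2\delta$. After scaling, this isomorphism is the identity on $\delta$, so it is a connection on $\omega_C^{\otimes m}$. A line bundle with a connection has degree zero in $k$. □

3.2 COROLLARY. *In characteristic zero, (0.2) fails in every relative dimension $n\geq1$, even for smooth fibres with smooth boundary. In characteristic $p$, the multiple of $H$ needed in (0.2) cannot be bounded independently of $p$.*

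*Proof.* Let $B=C^{n-1}$, and consider $(S\times B,\delta\times B)\to C$. Its relative log canonical bundle is relatively ample and restricts to $L$ on $S\times\{\mathrm{pt}\}$. Apply (3.1). □

3.3 *Example.* Some hypothesis on the singularities is needed. Let $\nu:S\to X$ be the homeomorphism defined by $\mathcal O_X=\pi_1^{-1}\mathcal O_C+I_\delta^2$. Then $X\to C$ is a flat family of Gorenstein curves, each with one ordinary cusp, and
$$\nu^*\omega_{X/C}=\omega_{\pi_1}(2\delta).$$
This has degree $2g$ on the fibres and degree $2-2g$ on $\delta$. So $\omega_{X/C}$ is relatively ample and is not nef.

3.4 *Remark.* In (0.4) one cannot take $m=1$. Moret-Bailly's families of stable curves of genus two have a Hodge bundle with a negative summand [MB81].

## 4. The relative log canonical bundle

Throughout this section, $f$, $M$ and $H$ are as in (0.6). We may assume $T$ is connected. Fix $b\ge1$ and global sections $u_1,\dots,u_s$ on $X$ which generate $bM$.

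4.1 *Construction.* Let $m$ be a positive multiple of $r$ which is prime to $p$. For $0\le c<b$ put
$$N_c=mH+cM.$$
Take $m$ so large that these line bundles have no higher direct images, and set
$$V_c=f_*N_c,\qquad V=\bigoplus_{c=0}^{b-1}V_c.$$

Choose a power $q>1$ of $p$ with $q\equiv1\pmod m$, and put
$$a=q-\frac{q-1}{m}.$$
Then $1\le a<q$. For each $c$, write $qc+q-1=c'+jb$ with $0\le c'<b$ and $j\ge0$. Since $K_{X/T}+\Delta=H-M$,

$$\begin{aligned}qN_c-(q-1)(K_{X/T}+\Delta)&=amH+(qc+q-1)M\\&=N_{c'}+(a-1)N_0+jbM.\end{aligned}\tag{4.1.1}$$

Let $u$ be a monomial of degree $j$ in the $u_i$. By (4.1.1) and (2.2.1), we can define
$$\Phi_{c,u}:V^{\otimes a}\to V_{c'}\otimes V_0^{\otimes(a-1)}\to V_c^{(q)}\subset V^{(q)}.$$
The first map is the projection, and the second is
$$w_1\otimes\dots\otimes w_a\mapsto\tau(u\,w_1\cdots w_a).$$
The maps $\Phi_{c,u}$ form a Frobenius system on $V$, defined over all of $T$.

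4.2 PROPOSITION. *Suppose the geometric fibre $G=X_t$ has an $F$-pure modification along $\Sigma$. For a suitable $m$, there is a reproduced subspace $W\subset V_t$ whose image in $H^0(G,mH)$ generates $mH$ on $G\setminus\Sigma$.*

*Proof.* Let $\pi:(Y,\Gamma)\to G$ and $E$ be as in (0.5). For a large multiple $m_0$ of $r$, the line bundle $m_0H-E$ is ample on $Y$, and all its large multiples are globally generated. So, after replacing $E$ by a multiple, we can find a multiple $m_1$ of $r$, prime to $p$, such that
$$A=m_1H-E$$
is ample and globally generated.

Let $d$ be prime to $p$ and large enough for (2.3), and large enough that $m=dm_1$ is allowed in (4.1). Put
$$W_c=H^0(Y,dA+cM)=H^0(Y,N_c-dE),\qquad W=\bigoplus_{c=0}^{b-1}W_c.$$
A section on $Y$ is determined by its restriction to $G\setminus\Sigma$. Since $G$ is $S_2$, a section of a line bundle over $G\setminus\Sigma$ extends uniquely to $G$. Thus $W_c\subset H^0(G,N_c)=(V_c)_t$. Since $dA$ is globally generated, $W_0$ generates $mH$ on $G\setminus\Sigma$.

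It remains to show that $W$ is reproduced. Let $w\in W_c$. By (2.3.1) and the proof of (2.3), part (1) of that lemma applies, so $w=\tau_Y(\sigma)$ for some
$$\sigma\in H^0\big(Y,\ qN_c-qdE-(q-1)(K_Y+\Gamma)\big).$$
By (0.5.3) and (4.1.1), this line bundle is a subsheaf of
$$\mathcal O_Y\big(amH+(c'+jb)M-qdE\big).$$
Since $a<q$, the latter is a subsheaf of
$$\mathcal O_Y\big(amH+(c'+jb)M-adE\big)=\mathcal O_Y\big(adA+(c'+jb)M\big).$$
By part (2) of (2.3), $\sigma$ is therefore a sum of products $u\,w_1\cdots w_a$, with $w_1\in W_{c'}$ and $w_2,\dots,w_a\in W_0$.

Now regard all these sections as sections on $G$. The traces $\tau_Y$ and $\tau_G$ agree on $G\setminus\Sigma$, so $w=\tau_G(\sigma)$. By (2.1), $\tau_G$ is the restriction of the trace of the family. Hence
$$w^{(q)}\in\sum_u\Phi_{c,u}(W^{\otimes a}),$$
as required. □

*Proof of* (0.6) *and* (0.2). Take $m$ and $W$ as in (4.2). Apply (0.9) to the composite
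$$f^*V\to f^*V_0\to\mathcal O_X(mH).$$
It shows that no closed point of $G\setminus\Sigma$ maps to the stable base locus of $H$. That locus is closed, so (0.6) follows.

If $G$ is $F$-pure, its identity map is an $F$-pure modification along the empty set. So under the hypotheses of (0.2) the stable base locus meets no fibre, and $H$ is semi-ample. □

*Proof of* (0.3). A normal crossing singularity $x_1\cdots x_l=0$ is Gorenstein. It is $F$-pure by Fedder's criterion [Fed83], since $(x_1\cdots x_l)^{p-1}\notin(x_1^p,\dots,x_{n+1}^p)$. This gives (1).

In (2) the fibres are nodal curves with distinct smooth marked points, so they are $F$-pure. Stability says that the displayed bundle is relatively ample. Apply (0.2) with $M=\mathrm{ev}^*\mathcal O(3)$.

In (3), $K_X+\Delta=(K_{X/T}+\Delta)+f^*K_T$ is a sum of two semi-ample classes. □

*Proof of* (0.7). Let $G$ be a closed fibre, and let $\Sigma$ be its finite set of non-$F$-pure points. Let $\pi:Y\to G$ be an isomorphism outside $\Sigma$ and a log resolution near $\Sigma$. Let $\Gamma$ be the strict transform of $\Delta$ plus the reduced exceptional divisor.

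Near $\pi^{-1}(\Sigma)$ the pair $(Y,\Gamma)$ has simple normal crossings and coefficients at most one. So $(Y,\Gamma)$ is $F$-pure everywhere. Condition (0.5.2) holds because the exceptional curves are negative definite, and (0.5.3) is log canonicity.

By (0.6), some multiple of $H$ has finite base locus on the projective scheme $X$. Such a line bundle is semi-ample, by the theorem of Zariski and Fujita [Fuj83b]. □

## 5. Direct images

We now assume that all geometric fibres are $F$-pure, and that $T$ is a connected scheme of finite type over an algebraically closed field $k$.

5.1 LEMMA. *One can choose $m$ in (4.1) so that:*

1. *$V_t$ is reproduced for every geometric point $t$;*
2. *for every $l\ge1$, the sheaf $E_l=f_*\mathcal O_X(lmH)$ is a vector bundle compatible with base change, and $V_0^{\otimes l}\to E_l$ is surjective.*

*Proof.* Choose a multiple $m_1$ of $r$, prime to $p$, such that $A=m_1H$ is $f$-generated and its positive multiples have no higher direct images. By (2.4), one $d$ prime to $p$ satisfies (2.3) on every fibre. Put $m=dm_1$.

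The proof of (4.2), with $Y=G$ and $E=0$, gives $W=V_t$. This proves (1). The surjectivity in (2) can be checked on fibres, where it is part (2) of (2.3) with $c=j=0$. □

*Proof of* (0.4). We prove the three statements for every multiple $lm$ of the integer $m$ of (5.1).

Let $t$ be a closed point, and let $w_1,\dots,w_\rho$ be a basis of $V_t$. Choose $c\in\mathbb A(k)$ as in (1.4.2), and let $Z\to T$ be the restriction of $\mathcal Z$ to $T\times\{c\}$. This map is finite and flat. The point $z=(w_1,\dots,w_\rho)$ of $Z$ lies over $t$, and the tautological sections $v_1,\dots,v_\rho$ generate $V|_Z$ at $z$. By (5.1.2), $E_l|_Z$ is generated at $z$ by global sections. This is (1).

For (2), let $x\in\mathbb P(E_l)$ be a closed point over $t$. Some global section of $E_l|_Z$ gives a section of $\mathcal O(1)$ on $\mathbb P(E_l)\times_TZ$ which is nonzero at $(x,z)$. By (1.2), $x$ is not in the stable base locus of $\mathcal O(1)$.

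For (3), note that the open subset of $Z$ on which $E_l|_Z$ is globally generated has open image in $T$. Taking a finite disjoint union, we get a single finite flat map $Z\to T$ for which this open subset $Z^\circ$ surjects onto $T$. This property survives base change, so we may replace $T$ by an irreducible component and assume it is integral.

Let $T'$ be the normalization of $T$ in a finite normal extension of $k(T)$ which contains the function fields of all components of $Z_{\mathrm{red}}$. By flatness, every component of $(Z\times_TT')_{\mathrm{red}}$ dominates $T'$. Each is finite and birational over $T'$, so it is a section.

Given a closed point $t'\in T'$, choose $z\in Z^\circ$ over its image in $T$, and choose a section through $(z,t')$. Pulling back global sections of $E_l|_Z$ along it shows that $E_l|_{T'}$ is globally generated at $t'$. □
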